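\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\half}{\tfrac12}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\meas}{\operatorname{meas}}

\begin{document}

\title{Uniform lower bounds for moments and large deviations of $\zeta'(\rho)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound for the $2k$-th moment of $\zeta'(\rho)$ which is uniform in the real number $k$ and has the order conjectured by Gonek and Hejhal when $k$ is fixed. It follows from a Gaussian lower bound for the number of simple critical zeros at which $|\zeta'(\rho)|/\log T$ is within a constant factor of $e^V$, valid for $|V|\le c\sqrt{\log T/\log\log T}$. Both results are unconditional. We also find the order of magnitude of the number of critical zeros with $|\zeta'(\rho)|\ge(\log T)^{1+\alpha}$, unconditionally for $0<\alpha<2$ and under the Riemann hypothesis for all $\alpha>0$.
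\end{abstract}

\maketitle

\section{Introduction}

Let $\rho$ run over the nontrivial zeros of $\zeta(s)$, write $\gamma=\Im\rho$, and let $N(T)$ count the zeros with $0<\gamma\le T$. This paper concerns the discrete moments
\[
J_k(T)=\frac1{N(T)}\sum_{0<\gamma\le T}|\zeta'(\rho)|^{2k}.
\]
S. M. Gonek \cite{Gonek1} and D. Hejhal \cite{Hejhal} predicted that $J_k(T)\asymp(\log T)^{k(k+2)}$. For $k>-3/2$, C. P. Hughes, J. P. Keating and N. O'Connell \cite{HKO} refined this to $J_k(T)\sim C_k(\log T)^{k(k+2)}$, with an explicit constant that satisfies
\begin{equation}\label{HKO}
C_k=(k\log k)^{-k^2}e^{O(k^2)}\qquad(k\ge2).
\end{equation}

Under the Riemann hypothesis (RH), Gonek \cite{Gonek} evaluated $J_1(T)$ and N. Ng \cite{Ng} found the order of $J_2(T)$. M. B. Milinovich and N. Ng \cite{MN} obtained conditional lower bounds of the predicted order for positive integers $k$. P. Gao \cite{Gao} then proved under RH that
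\begin{equation}\label{Gao}
J_k(T)\gg_k(\log T)^{k(k+2)}
\end{equation}
for every fixed $k\ge0$, matching the upper bound of S. Kirila \cite{Kirila}. Assuming also that the zeros are simple, W. Heap, J. Li and J. Zhao \cite{HLZ} proved \eqref{Gao} for negative rational $k$, and P. Gao and L. Zhao \cite{GZ} proved it for all negative $k$.

In \eqref{Gao} the exponent is fixed and the constant is unspecified. We obtain a bound that holds for all $k$ simultaneously. Let $J_k^*(T)$ be defined as $J_k(T)$, but with the sum restricted to simple zeros on the critical line. It makes sense for every real $k$, and $J_k(T)\ge J_k^*(T)$ whenever $J_k(T)$ is defined.

\begin{theorem}\label{thm1}
There is an absolute constant $c>0$ such that, for all $T\ge1/c$ and all real $k$,
\[
J_k^*(T)\ge c\Big(\frac{c}{(|k|+2)^2\log(|k|+2)}\Big)^{k^2}(\log T)^{k(k+2)}.
\]
\end{theorem}

No hypothesis is assumed, and the bound stays nontrivial until $|k|$ reaches the order $\sqrt{\log T/\log\log T}$. We deduce it from a statement about individual sizes of $\zeta'(\rho)$. Let $N^*(T;V,C)$ be the number of simple zeros $\rho=\half+i\gamma$ with
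\[
0<\gamma\le T,\qquad e^{V-C}\le\frac{|\zeta'(\rho)|}{\log T}\le e^{V+C}.
\]

\begin{theorem}\label{thm2}
There are absolute constants $c,C>0$ with the following property. Let $V\in\mathbb R$, $W\ge1$ and $\kappa=2+|V|/W$. If
\begin{equation}\label{hyp}
e^W\kappa^2\log\kappa\le c\log T,
\end{equation}
then
\begin{equation}\label{local}
N^*(T;V,C)\ge c\,N(T)\frac{e^{-V^2/W}}{\sqrt{\log\log T}}.
\end{equation}
\end{theorem}

Taking $W=1$, we see that the values $\log|\zeta'(\rho)|$ come within a bounded distance of every point of $[-c'\sqrt{\log T/\log\log T},\,c'\sqrt{\log T/\log\log T}]$, for some $c'>0$. Extreme values of this size were found conditionally by Ng \cite{Ng2}, using the resonance method of K. Soundararajan \cite{Sound}. When $V\ll\log\log T$ one may take $W=\log\log T-O(1)$. The next result shows that \eqref{local} is then best possible in the upper tail.

\begin{theorem}\label{thm3}
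Fix $\alpha>0$ and let $V\sim\alpha\log\log T$. If $\alpha\ge2$, assume RH. Then
\[
\#\big\{\rho=\half+i\gamma:\ 0<\gamma\le T,\ |\zeta'(\rho)|\ge e^V\log T\big\}\asymp_\alpha N(T)\frac{e^{-V^2/\log\log T}}{\sqrt{\log\log T}}.
\]
\end{theorem}

As far as we know, all three theorems are new even if RH is granted. They fall short of the conjecture in \cite{HKO}: we obtain no asymptotic formula, and for large $k$ Theorem \ref{thm1} has $k^2\log k$ where \eqref{HKO} has $k\log k$. The known lower bounds for the continuous moments of $\zeta(\half+it)$ have the same defect \cite{CG,AC}. Our absolute constants come from a compactness argument and are not computed.

The work closest to Theorem \ref{thm2} is that of L.-P. Arguin and N. Creighton \cite{AC}. For fixed $\alpha>0$ they bound from below the measure of the set where $|\zeta(\half+it)|>(\log T)^\alpha$. Like them, we tilt the primes up to about $T^{c/k^2}$. The division of the primes into blocks and the use of truncated exponentials come from A. J. Harper \cite{Harper} and from W. Heap and K. Soundararajan \cite{HS}. To find simple zeros in the rare set selected by the tilt, we pass to a stationary scaling limit. There we apply a form of the method of N. Levinson \cite{Lev}, which detects simple zeros as D. R. Heath-Brown \cite{HB} and A. Selberg observed. It is phrased through the convexity of logarithmic means, as in B. Jessen and H. Tornehave \cite{JT}. Our calculation of mollified moments is modelled on that of M. P. Young \cite{Young}.

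\section{Preliminaries}

Throughout, $L=\log T$ and $p$ denotes a prime. We use Mertens' estimates and $N(T)\asymp TL$ without comment. Fix a smooth function $w:\mathbb R\to[0,1]$, supported in $[1/2,3/4]$ and not identically zero, and put
\[
\langle f\rangle=\int f(t)w(t/T)\,dt\Big/\int w(t/T)\,dt.
\]

Let the $X_p$ be independent and uniform on the unit circle, and extend $X_n$ completely multiplicatively. A \emph{polynomial} is a finite sum
\[
A=\sum_{(h,l)=1}\widehat A(h,l)X_h\overline{X_l}.
\]
We write $A(t)$ for its value at $X_p=p^{-it}$. Its \emph{length} is the largest $hl$ that occurs, and $S(A)=\sum|\widehat A(h,l)|$. Both quantities are submultiplicative. Since $|\widehat A(h,l)|\le\E|A|$, we have
\begin{equation}\label{SA}
S(A)\le T^{o(1)}\E|A|\quad\text{if $A$ has length $T^{o(1)}$.}
\end{equation}

\begin{lemma}\label{MV}
Let $A$ have length at most $T^{3/4}$, and let $a,b$ be bounded complex numbers with $|a+b|\gg1$. Put
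\[
D_A(a,b)=\zeta\Big(1+\frac{a+b}L\Big)\sum_{(h,l)=1}\frac{\widehat A(h,l)}{l^{1/2+a/L}h^{1/2+b/L}}.
\]
Then, with an error $O(T^{-2/5}S(A))$ in each case,
\begin{align}
\langle A\rangle&=\E A,\label{mv0}\\
\langle\zeta(\half+it+\tfrac aL)A\rangle&=\sum_l\widehat A(1,l)\,l^{-1/2-a/L},\label{mv1}\\
\langle\zeta(\half+it+\tfrac aL)\zeta(\half-it+\tfrac bL)A\rangle&=D_A(a,b)+\big\langle(t/2\pi)^{-(a+b)/L}\big\rangle D_A(-b,-a).\label{mv2}
\end{align}
\end{lemma}

\begin{proof}
We may take $A=X_h\overline{X_l}$. If $nh\ne l$, then $|\log(nh/l)|\gg T^{-3/4}$, so integration by parts gives $\langle(nh/l)^{-it}\rangle\ll T^{-10}$. This proves \eqref{mv0}. It also proves \eqref{mv1}, because $\zeta(s)=\sum_{n\le T}n^{-s}+O(T^{-1/2})$ at the points concerned.

By \cite[Lemmas 4 and 5]{Young}, the left side of \eqref{mv2} is, up to $O(T^{-10})$, the average of a sum of two terms. The first is
\[
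\frac1{l^{1/2+a/L}h^{1/2+b/L}}\cdot\frac1{2\pi i}\int_{(1)}\zeta\Big(1+\frac{a+b}L+2s\Big)(hl)^{-s}\mathcal K(s,t)\frac{ds}s.
\]
Here $\mathcal K$ is holomorphic for $-9/20\le\Re s\le1$, equals $1$ at $s=0$, vanishes at $s=-(a+b)/(2L)$, and is $O(L^2t^{\Re s}e^{-|\Im s|})$. The second term is obtained by replacing $(a,b)$ with $(-b,-a)$ and multiplying by $(t/2\pi)^{-(a+b)/L}(1+O(1/t))$. Moving both contours to $\Re s=-9/20$ gives \eqref{mv2}.
\end{proof}

The following is the version of Levinson's method that we need.

\begin{lemma}\label{Levinson}
Let $G,H$ be random entire functions whose joint law is invariant under all translations $z\mapsto z+iy$, $y\in\mathbb R$. Suppose that $\E(|G(z)|^2+|H(z)|^2)$ is locally bounded, that almost surely $|G|=|H|$ on the imaginary axis, and that
\[
\E|H(-1)|^2<e,\qquad\E|G(2)|^2<e^{-2},\qquad\lim_{x\to+\infty}\E\big(|H(x)-1|^2+|G(x)|^2\big)=0.
\]
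Then $G\not\equiv H$ almost surely, and with positive probability there is a real $y$ with $G(iy)=H(iy)\ne0$.
\end{lemma}

\begin{proof}
The first assertion holds because $H(x)-G(x)\to1$ in probability.

For $f\in\{G,H\}$ put $\phi_f(x)=\E\log|f(x)|$. For each $m\ge1$, the function $\E\max(\log|f(z)|,-m)$ is subharmonic and depends only on $x=\Re z$, so it is convex in $x$. When $f=H$ it tends to $0$ as $x\to+\infty$, and is therefore nonnegative. Letting $m\to\infty$, we find that $\phi_G$ and $\phi_H$ are convex and that $\phi_H\ge0$. Since $\phi_G(0)=\phi_H(0)$ is finite, convexity shows that $\phi_G$ is finite everywhere.

Jensen's inequality gives $\phi_H(-1)<1/2$ and $\phi_G(2)<-1$. Hence
\[
\phi_H'(0-)\ge\phi_H(0)-\phi_H(-1)>-\half,\qquad\phi_G'(0+)\le\half\big(\phi_G(2)-\phi_G(0)\big)<-\half.
\]
Let $n_0$ be the expected number of zeros $iy$ of $H$ with $0\le y<1$. The Laplacian of $\log|H|$ is $2\pi$ times the counting measure of the zeros. Taking expectations gives $\phi_H'(0+)-\phi_H'(0-)=2\pi n_0$, and so
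\begin{equation}\label{slope}
(\phi_H-\phi_G)'(0+)>2\pi n_0.
\end{equation}

The meromorphic function $\Theta=H/G$ has modulus $1$ on the imaginary axis, and thus has neither zeros nor poles there. Let $\Delta_m$ be the increase of $\arg\Theta(iy)$ over $0\le y\le m$. By the Cauchy--Riemann equations,
\begin{equation}\label{wind}
\Delta_1=\lim_{x\to0+}\frac1x\int_0^1\log|\Theta(x+iy)|\,dy.
\end{equation}
To take expectations here, put $Q_f=\iint_{|z|\le5}|\log|f||$, which has finite mean. The number of zeros $z_i$ of $f$ in $|z|\le4$ is $O(Q_f)$. The harmonic function $\log|f(z)|-\sum_i\log|z-z_i|$ has $L^1$ norm $O(Q_f)$ on $|z|<4$, and hence gradient $O(Q_f)$ on $|z|\le2$. Each function $x\mapsto\int_0^1\log|x+iy-z_i|\,dy$ is $\pi$-Lipschitz. So the quotient in \eqref{wind} is $O(Q_G+Q_H)$ for $0<x\le1$. Dominated convergence and \eqref{slope} give $\E\Delta_1>2\pi n_0$.

The equation $\Theta(iy)=1$ has at least $\Delta_m/(2\pi)-1$ distinct solutions in $[0,m)$. If the second assertion were false, then almost surely each solution would be a zero of $H$. By stationarity, $m\E\Delta_1\le2\pi(mn_0+1)$ for every positive integer $m$, which is a contradiction.
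\end{proof}

The last lemma is used only for Theorem \ref{thm3}. It is due to L.-P. Arguin and E. Bailey \cite{AB} for $\alpha<2$, and to L.-P. Arguin, E. Bailey and A. Roberts \cite{ABR} under RH.

\begin{lemma}\label{upper}
Fix $\alpha>0$ and let $V\sim\alpha\log\log T$. If $\alpha\ge2$, assume RH. Then
\[
\meas\{t\in[T,2T]:\log|\zeta(\half+it)|>V\}\ll_\alpha T\frac{e^{-V^2/\log\log T}}{\sqrt{\log\log T}}.
\]
\end{lemma}

\section{Proof of Theorem \ref{thm2}}

\subsection{The lower bound principle}

Suppose that the theorem is false. Then for every positive integer $B$ there is a triple $(T,V,W)$ for which \eqref{hyp} holds and \eqref{local} fails, with
\[
c=e^{-B^3},\qquad C=B.
\]
Fix such a sequence. In this section $B$ is large, limits are taken as $B\to\infty$, and implied constants do not depend on $B,T,V,W$. Note that $L\ge e^{B^3}\kappa^2$.

Put $T_0=(B\kappa)^2$ and $T_j=T_0^{e^j}$. Let $J_0$ and $J$ be the largest integers with
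\[
\kappa^2\log T_{J_0}\le L/B^3,\qquad\log T_J\le L/B^3.
\]
By \eqref{hyp},
\begin{equation}\label{J}
J_0\ge W+B^2,\qquad1\le J-J_0\ll\log\kappa.
\end{equation}
Let $I_0=(1,T_0]$ and $I_j=(T_{j-1},T_j]$. For $0\le j\le J$ define
\[
s_j=\sum_{p\in I_j}\frac1p,\qquad\cP_j=\sum_{p\in I_j}\ \sum_{\substack{r\ge1\\p^r\le T_j^3}}\frac{X_p^r}{rp^{r/2}},\qquad P_j=\Re\cP_j,
\]
and set
\[
P=\sum_{j=0}^JP_j,\qquad P^*=\sum_{j=1}^{J_0}P_j,\qquad\sigma^2=\sum_{j=0}^Js_j.
\]
Thus $e^{s_0}\asymp\log T_0$, $s_j\asymp1$ for $j\ge1$, $\sigma\to\infty$ and $\sigma^2\le\log L$.

Next we choose the tilt. Let $\Psi(k)=\log\E e^{2kP^*}$. For complex $|k|\le2\kappa$, Taylor expansion shows that a prime $p\in(T_0,T_{J_0}]$ contributes $k^2/p+O(|k|^2\kappa^2/p^2)$ to $\Psi(k)$. Summing, and using Cauchy's estimate, we get
\[
\Psi(k)=k^2(J_0+O(1)),\qquad\Psi'(k)=2k(J_0+O(1))\qquad(|k|\le\kappa).
\]
So there is a real $k$ between $0$ and $V/W$ with $\Psi'(k)=2V$. We fix this $k$ for the rest of the section. It satisfies
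\begin{equation}\label{saddle}
|k|\le\kappa,\qquad k\ll|V|/J_0,\qquad2kV-\Psi(k)=V^2/J_0+O(k^2).
\end{equation}
Put $k_j=k$ for $1\le j\le J_0$, and $k_j=0$ for all other $j$. Let
\[
K_j=\begin{cases}B\kappa(J_0+1-j),&0\le j\le J_0,\\B(J+1-j),&J_0<j\le J,\end{cases}
\qquad E_j(x)=\sum_{0\le n\le K_j^2}\frac{x^n}{n!}.
\]
We define
\[
R=\int_{-1}^1e^{-iuV}\prod_{j=0}^JE_j\big((k_j+iu)P_j\big)\,du,\qquad\cN=\prod_{j=0}^JE_j(-\cP_j).
\]
Since $\sum_jK_j^2\log T_j\ll L/B$, both polynomials have length $T^{o(1)}$, and $S(\cN)\le T^{o(1)}$. Let $\nu$ be the probability measure given by
\[
\E_\nu f=\langle|R|^2f\rangle/\langle|R|^2\rangle.
\]
Lemma \ref{model} below shows in particular that $R\ne0$.

The large primes are mollified by
\[
M(s)=\sum_{\substack{n\le T^{1/3}\\p\mid n\Rightarrow p>T_J}}\frac{\mu(n)}{n^{s+1/L}}\Big(1-\frac{3\log n}L\Big).
\]
Writing $s=\half+it+z/L$, we put
\[
F_t(z)=\frac{\zeta'(s)}L\cN(t),\quad M_t(z)=M(s),\quad G_t(z)=F_t(z)M_t(z),\quad H_t(z)=\Big(\zeta(s)+\frac{\zeta'(s)}L\Big)M(s)\cN(t).
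\]
The theorem reduces to two propositions.

\begin{proposition}\label{weight}
For all $t$ in a set of $\nu$-measure $1-o(1)$,
\[
\big|\log|\cN(t)|+V\big|\le2\log B,\qquad\frac{d\nu}{dt}\le e^{O(B)}\frac{\sqrt{\log L}}Te^{V^2/W}.
\]
\end{proposition}

\begin{proposition}\label{moments}
There are continuous functions $c_G,c_H$ on $\mathbb R$ such that, locally uniformly in $z\in\mathbb C$,
\begin{gather*}
\E_\nu H_t(z)\to1,\qquad\E_\nu|H_t(z)|^2\to c_H(\Re z),\qquad\E_\nu|G_t(z)|^2\to c_G(\Re z),\\
B^{-4}\E_\nu\big(|F_t(z)|^2+|M_t(z)|^2\big)\to0.
\end{gather*}
Moreover $c_H(-1)<e$ and $c_G(2)<e^{-2}$, while $c_H(x)\to1$ and $c_G(x)\to0$ as $x\to+\infty$.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{thm2}]
Let $Y\le B$ tend to infinity so slowly that the four limits in Proposition \ref{moments} are uniform for $|z|\le2Y$. Choose $t$ according to $\nu$ and, independently, $\eta$ uniformly in $[0,Y]$. Consider the random functions
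\[
G^{(B)}(z)=G_t(z+i\eta),\qquad H^{(B)}(z)=H_t(z+i\eta).
\]
By the mean value inequality, their suprema on any fixed disc are bounded in mean square. By the theorems of Montel and Prokhorov, along a subsequence they converge in law, for the topology of locally uniform convergence, to a pair $(G,H)$ of random entire functions. Likewise $B^{-2}F_t(z+i\eta)$ and $B^{-2}M_t(z+i\eta)$ converge to zero. By Skorokhod's representation theorem we may suppose that all four converge almost surely.

A vertical translation by $y$ changes the law of $(G^{(B)},H^{(B)})$ by $O(|y|/Y)$ in total variation, so the limit is stationary. On the critical line the functional equation gives $\Re(\zeta'/\zeta)=-L/2+O(1)$ at our heights, away from zeros. Therefore
\[
|H_t(iy)|^2-|G_t(iy)|^2\ll|H_t(iy)-G_t(iy)|^2/L,
\]
and $|G|=|H|$ on the imaginary axis. The other hypotheses of Lemma \ref{Levinson} follow from Proposition \ref{moments} and Fatou's lemma. Hence, with positive probability, $G\not\equiv H$ and $G(iy_0)=H(iy_0)\ne0$ for some real $y_0$.

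Take such an outcome and a closed disc $D$, centred at $iy_0$, on which $H$ does not vanish. For large $B$ we have $|H^{(B)}|\ge1/B$ on $D$. There the function
\[
g_B=1-\frac{G^{(B)}}{H^{(B)}}=\frac{\zeta(s)}{\zeta(s)+\zeta'(s)/L},\qquad s=\half+it+\frac{z+i\eta}L,
\]
vanishes exactly at the zeros of $\zeta$, and $g_B'=1$ at each of them. By Hurwitz's theorem $g_B$ has zeros tending to $iy_0$, so $1-G/H$ has derivative $1$ at $iy_0$. After shrinking $D$, it follows that $\zeta$ has exactly one zero $\rho$, counted with multiplicity, in the corresponding disc. That disc is symmetric about the critical line, so $\rho=\half+i\gamma$.

At this zero $|F_tM_t|=|H_t|\ge1/B$, while $|F_t|,|M_t|\le B^2$ for large $B$. We conclude that, along our subsequence, for a set of $t$ of $\nu$-measure $\gg1$ there is a simple zero $\rho=\half+i\gamma$ with
\[
|\gamma-t|\le\frac{2B}L,\qquad B^{-3}\le\frac{|\zeta'(\rho)\cN(t)|}L\le B^2.
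\]
Intersect this set with the one in Proposition \ref{weight}. The intersection has Lebesgue measure at least $e^{-O(B)}Te^{-V^2/W}/\sqrt{\log L}$. The associated zeros are counted by $N^*(T;V,5\log B)$, and each accounts for a set of $t$ of length at most $4B/L$. Hence
\[
N^*(T;V,B)\ge e^{-O(B)}N(T)\frac{e^{-V^2/W}}{\sqrt{\log L}}.
\]
For large $B$ this contradicts the failure of \eqref{local} with $c=e^{-B^3}$.
\end{proof}

\subsection{The random model}

Write
\[
\E_kf=e^{-\Psi(k)}\E(e^{2kP^*}f),\qquad\|f\|_q=(\E_k|f|^q)^{1/q},\qquad\E_Rf=\E(|R|^2f)/\E|R|^2.
\]
Under $\E_k$ the $X_p$ remain independent, and $\E_kP=V$. For $p\in I_j$ the density of $X_p$ is $1+O(|k_j|/\sqrt p)=1+O(1/B)$. Each prime thus contributes to $P$ a term of size $O(p^{-1/2})$ and variance $\asymp1/p$. Expanding the characteristic functions of these terms, for all but boundedly many $p$, gives an absolute $c_0\in(0,1/4]$ with
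\begin{equation}\label{char}
|\E_ke^{iuP_j}|\le e^{-c_0u^2s_j}\qquad(|u|\le3).
\end{equation}

Suppose that $Q=\sum_{p\in I_j}Q_p(X_p)$, where $\E Q_p=0$ and $Q_p\ll p^{-1/2}$. Then $\E_kQ\ll|k_j|s_j$, and Hoeffding's lemma gives
\begin{equation}\label{Hoeff}
\E_ke^{\lambda|Q|}\le4\exp\big(O((\lambda|k_j|+\lambda^2)s_j)\big)\quad(\lambda\ge0),\qquad\|Q\|_q\ll_q(1+|k_j|)\sqrt{s_j}.
\end{equation}
The second bound follows from the first with $1/\lambda=(1+|k_j|)\sqrt{s_j}$.

The exponential series shows that $|e^{-x}E_j(x)-1|\le2^{-K_j^2}e^{3|x|}$. Also $(1+|k_j|)^2s_j=o(K_j^2)$, uniformly in $j$. So for any random variable $x$ with $|x|\le(1+|k_j|)|\cP_j|$ we have
\begin{align}
\|e^{-x}E_j(x)-1\|_8&\le e^{-K_j^2/2},\label{trunc}\\
|e^{-x}E_j(x)-1|&\le e^{-K_j^2/2}\quad\text{wherever }|\cP_j|\le K_j.\label{truncpt}
\end{align}
Note that $\sum_je^{s_j-K_j^2/2}\to0$.

\begin{lemma}\label{model}
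We have $\E|R|^2\asymp e^{\Psi(k)}/\sigma$ and, uniformly for $0\le v\le1$,
\begin{equation}\label{tight}
\E_R|e^{iv(P-V)}-1|^2\ll v+o(1).
\end{equation}
If each $Y_j$ is a continuous function of $(X_p)_{p\in I_j}$ and $\sum_je^{s_j}\|Y_j-1\|_4\to0$, then
\begin{equation}\label{stable}
\E_R\Big|\prod_jY_j-1\Big|^2\to0.
\end{equation}
\end{lemma}

\begin{proof}
Let $U_j(u)$ be continuous functions of $u\in[-1,1]$ and $(X_p)_{p\in I_j}$. Suppose that $\|U_j(u)-1\|_2\le\delta_j$, where $\delta=\sum_je^{s_j}\delta_j\to0$. We claim that
\begin{equation}\label{claim}
\E_k\Big|\int_{-1}^1e^{iu(P-V)}\Big(\prod_jU_j(u)-1\Big)du\Big|^2\ll\frac\delta\sigma.
\end{equation}
Expand the square as an integral over $u,u'$ and use independence. Apart from the factor $e^{-i(u-u')V}$, the integrand is a sum of four products over $j$, two with each sign. In each product the $j$-th factor is $\E_ke^{i(u-u')P_j}+O(\delta_j)$. Put $b_j=e^{-c_0(u-u')^2s_j}$, so that $b_j\ge e^{-s_j}$. By \eqref{char}, each product differs from $\E_ke^{i(u-u')P}$ by at most
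\[
\prod_j\big(b_j+O(\delta_j)\big)-\prod_jb_j\ll\delta e^{-c_0(u-u')^2\sigma^2}.
\]
The main terms cancel, and integration proves \eqref{claim}.

Now take $U_j(u)=e^{-x}E_j(x)$ with $x=(k_j+iu)P_j$, and put $g(\xi)=\int_{-1}^1e^{iu\xi}du$. By \eqref{trunc} and \eqref{claim},
\begin{equation}\label{Rg}
\E_k\big|Re^{-kP^*}-g(P-V)\big|^2=o(1/\sigma).
\end{equation}
Furthermore,
\[
\E_kg(P-V)^2=\int_{-2}^2(2-|u|)\,\E_ke^{iu(P-V)}\,du\asymp\frac1\sigma.
\]
Indeed $P-V$ is a centred sum of uniformly bounded independent variables, with variance $\asymp\sigma^2\to\infty$. After rescaling $u$ by the standard deviation, the central limit theorem applies, and \eqref{char} gives dominated convergence. This proves the estimate for $\E|R|^2$.

The function $g(\xi)(e^{iv\xi}-1)$ is the difference of the integrals of $e^{iu\xi}$ over $[1,1+v]$ and $[-1,-1+v]$. By \eqref{char}, its mean square at $\xi=P-V$ is $O(v/\sigma)$. With \eqref{Rg}, this gives \eqref{tight}.

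Finally, H\"older's inequality shows that \eqref{claim} also applies to $U_j(u)Y_j$. So \eqref{Rg} remains true with $R\prod_jY_j$ in place of $R$, and subtraction gives \eqref{stable}.
\end{proof}

\subsection{Proof of Proposition \ref{weight}}

By \eqref{SA} and \eqref{mv0}, every polynomial $A$ of length $T^{o(1)}$ satisfies $\langle|RA|^2\rangle=(1+o(1))\E|RA|^2$. In particular,
\begin{equation}\label{transfer}
\E_\nu|A|^2=(1+o(1))\E_R|A|^2.
\end{equation}

First take $Y_j=1+|\cP_j|^2/K_j^2$. By \eqref{Hoeff},
\[
\sum_je^{s_j}\|Y_j-1\|_4\ll\frac{s_0e^{s_0}}{T_0}+\frac1{B^2}\to0.
\]
By \eqref{stable} and \eqref{transfer}, $\prod_jY_j(t)\le2$ with $\nu$-probability $1-o(1)$. Hence the set
\[
\mathcal G=\{t:|\cP_j(t)|\le K_j\text{ for }0\le j\le J\}
\]
has $\nu$-measure $1-o(1)$. On $\mathcal G$, \eqref{truncpt} gives
\begin{equation}\label{onG}
|\cN(t)|=(1+o(1))e^{-P(t)},\qquad|R(t)|\le3e^{kP^*(t)}.
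\end{equation}

Next, for $0\le v\le1$ put $A_v=e^{-ivV}\prod_jE_j(ivP_j)$. Apply \eqref{stable} with $Y_j=e^{-ivP_j}E_j(ivP_j)$, and then use \eqref{tight} and \eqref{transfer}. This gives $\E_\nu|A_v-1|^2\ll v+o(1)$, uniformly in $v$. On $\mathcal G$ we have $A_v(t)=e^{iv(P(t)-V)}+o(1)$, so
\[
\int_{\mathcal G}|e^{iv(P(t)-V)}-1|^2\,d\nu(t)\ll v+o(1).
\]
Average over $0\le v\le2/\log B$. When $|P(t)-V|>\log B$, the average of the integrand is at least $1$. Thus $|P(t)-V|\le\log B$ on a subset of $\mathcal G$ of $\nu$-measure $1-o(1)$. By \eqref{onG}, the first assertion holds on this subset.

On the same subset, \eqref{J} gives
\[
|P(t)-P^*(t)|\ll\sqrt{T_0}+\sum_{j>J_0}K_j\ll B\kappa,
\]
so $P^*(t)=V+O(B\kappa)$. By \eqref{onG}, Lemma \ref{model} and \eqref{saddle},
\[
\frac{d\nu}{dt}\ll\frac\sigma Te^{2kP^*(t)-\Psi(k)}\le\frac\sigma T\exp\Big(\frac{V^2}{J_0}+O(B\kappa|k|)\Big).
\]
Finally, \eqref{saddle} and \eqref{J} give
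\[
\kappa|k|\ll1+\frac{V^2}{J_0W},\qquad\frac{V^2}W-\frac{V^2}{J_0}\ge\frac{B^2V^2}{J_0W}.
\]
So the exponent is at most $V^2/W+O(B)$, as required. \qed

\subsection{Proof of Proposition \ref{moments}}

We treat the small primes first. For bounded $a$, let
\[
\cZ_j(a)=\prod_{p\in I_j}\big(1-X_pp^{-1/2-a/L}\big)^{-1},\qquad\cZ(a)=\prod_{j=0}^J\cZ_j(a).
\]
We have $\log\cZ_j(0)=\cP_j+O(T_j^{-1/2})$. Also $\log\cZ_j(a)-\log\cZ_j(0)=Q\log T_j/L$, with $Q$ as in \eqref{Hoeff}. Using $|e^x-1|\le|x|e^{|x|}$ together with \eqref{Hoeff} and \eqref{trunc}, we obtain
\[
\|E_j(-\cP_j)\cZ_j(a)-1\|_4\ll e^{-K_j^2/2}+T_j^{-1/2}+(1+|k_j|)\sqrt{s_j}\,\frac{\log T_j}L.
\]
After multiplication by $e^{s_j}$, these bounds have sum $o(1)$. For the last term, the indices $j\ge1$ contribute $O(B^{-3})$, and $j=0$ contributes $O((\log L)^3/L)$ because $T_0\le L$. By \eqref{stable},
\begin{equation}\label{small}
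\E_R|\cN\cZ(a)-1|^2\to0,
\end{equation}
locally uniformly in $a$.

Fix $r\ge2$ and let $z=x+iy$ with $|z|\le r-1$. Implied constants may now depend on $r$. As a polynomial, $M_t(z)$ has length at most $T^{1/3}$ and $S(M_t(z))\ll T^{1/6}$. By \eqref{SA}, each use of Lemma \ref{MV} below has an error $O(T^{-1/15+o(1)})$ after division by $\E|R|^2$.

Apply \eqref{mv1} to $|R|^2\cN M_t(z)$. Only the term $n=1$ of $M$ contributes, so \eqref{small} gives
\[
\E_\nu\big(\zeta(\half+it+\tfrac aL)M_t(z)\cN(t)\big)=\E_R(\cN\cZ(a))+o(1)=1+o(1).
\]
Applying $1+\partial_a$ at $a=z$, by Cauchy's formula, shows that $\E_\nu H_t(z)\to1$.

For the second moments, let $|a|=r$ and $|b|=r+1$, and consider
\[
I(a,b)=\E_\nu\Big(\zeta\big(\half+it+\tfrac{a+iy}L\big)\zeta\big(\half-it+\tfrac{b-iy}L\big)|M_t(z)\cN(t)|^2\Big).
\]
Put
\[
f(v)=e^{-(x+1)v}\max(0,1-3v),\qquad Z(u)=\zeta(1+u/L)\prod_{p\le T_J}\big(1-p^{-1-u/L}\big).
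\]
For $A=|R\cN M_t(z)|^2$ the small and large primes separate, giving
\begin{equation}\label{factor}
\frac{D_A(a+iy,b-iy)}{\E|R|^2}=\E_R\Big(\cN\cZ(a+iy)\,\overline{\cN\cZ(\bar b+iy)}\Big)\,\Sigma(a,b),
\end{equation}
where
\[
\Sigma(a,b)=Z(a+b)\sum_{\substack{h,l\\p\mid hl\Rightarrow p>T_J}}\mu(h)\mu(l)f\Big(\frac{\log h}L\Big)f\Big(\frac{\log l}L\Big)\frac{(h,l)^{1+(a+b)/L}}{h^{1+b/L}l^{1+a/L}}.
\]
The expectation on the right of \eqref{factor} tends to $1$ by \eqref{small}.

To evaluate $\Sigma$, write
\[
f(v)=\frac1{2\pi i}\int_{(r+3)}\widetilde f(u)e^{-uv}\,du,\qquad\widetilde f(u)=\frac{3e^{(u-x-1)/3}}{(u-x-1)^2}.
\]
The sum over $h,l$ then becomes an Euler product with factors
\[
1-p^{-1-(b+u_1)/L}-p^{-1-(a+u_2)/L}+p^{-1-(u_1+u_2)/L}\qquad(p>T_J).
\]
Therefore, with both integrals on the line of real part $r+3$,
\begin{equation}\label{double}
\Sigma(a,b)=\frac1{(2\pi i)^2}\iint\widetilde f(u_1)\widetilde f(u_2)\frac{Z(a+b)Z(u_1+u_2)}{Z(b+u_1)Z(a+u_2)}\big(1+O(T_J^{-1})\big)\,du_1\,du_2.
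\end{equation}

Let $\omega=L\prod_{p\le T_J}(1-1/p)\asymp B^3$. Since $\sum_{p\le T_J}|p^{-u/L}-1|/p\ll|u|/\omega$ for $|u|\le\omega$, we have $Z(u)\sim\omega/u$ locally uniformly for $u\ne0$, and $|Z(u)|\asymp\omega/|u|$ for $0<|u|\le\omega$. If $\Re u\ge1$ and $\omega\le|u|\le3L$, the prime number theorem gives
\[
\sum_{p>T_J}p^{-1-u/L}=\int_{\log T_J}^\infty e^{-uv/L}\frac{dv}v+O(1)=O(1).
\]
Thus $|Z(u)|\asymp1+\omega/|u|$ for $\Re u\ge1$ and $|u|\le3L$. On the whole half-plane $\Re u\ge1$, the Euler product gives $|Z(u)|^{\pm1}\le Z(1)\ll\omega$.

It follows that the part of \eqref{double} with $\max(|u_1|,|u_2|)>L$ is $O(\omega^4/L)=o(1)$. On the remaining part the integrand is
\[
\ll\frac1{|u_1u_2(u_1+u_2)|}+\frac1{|u_1u_2|^{3/2}},
\]
which is integrable. By dominated convergence, uniformly in our parameters,
\begin{align*}
\Sigma(a,b)&\to\frac1{a+b}\cdot\frac1{(2\pi i)^2}\iint\widetilde f(u_1)\widetilde f(u_2)\frac{(b+u_1)(a+u_2)}{u_1+u_2}\,du_1\,du_2\\
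&=\frac1{a+b}\int_0^1(bf-f')(af-f')\,dv=\frac12+\frac1{a+b}\Big(\int_0^1f'^2+ab\int_0^1f^2\Big).
\end{align*}
Here we used $1/(u_1+u_2)=\int_0^\infty e^{-(u_1+u_2)v}dv$. The interchange is justified by truncating the vertical integrals and using Plancherel's theorem.

The same calculation applies to $(-b,-a)$. Hence \eqref{mv2} gives
\[
I(a,b)\to\frac{1+e^{-a-b}}2+\Big(\int_0^1f'^2+ab\int_0^1f^2\Big)\int_0^1e^{-(a+b)v}\,dv.
\]
Both sides are holomorphic for $|a|\le r$, $|b|\le r+1$. By Cauchy's formula we may apply $(1+\partial_a)(1+\partial_b)$, or $\partial_a\partial_b$, at $a=b=x$. This proves the existence of the limits $c_H(x)$ and $c_G(x)$. They are given by
\begin{equation}\label{cq}
\frac{q(0)^2+q(1)^2}2+\int_0^1f'^2\int_0^1q^2+\int_0^1f^2\int_0^1q'^2,
\end{equation}
with $q(v)=(1-v)e^{-xv}$ and $q(v)=ve^{-xv}$ respectively.

At $x=-1$ we have $\int f'^2=3$ and $\int f^2=1/9$, so
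\[
c_H(-1)=\frac12+\frac{3(e^2-5)}4+\frac{e^2-1}{36}<2.47<e.
\]
At $x=2$ we have $\int f'^2=3(5-e^{-2})/4$ and $\int f^2=(1-e^{-2})/12$, so
\[
c_G(2)<\frac{e^{-4}}2+\frac{15}4\cdot\frac{1-13e^{-4}}{32}+\frac1{12}\cdot\frac18<0.11<e^{-2}.
\]
As $x\to+\infty$ we have $\int f'^2\sim x/2$ and $\int f^2\sim1/(2x)$. The first choice of $q$ has the same asymptotics, so $c_H(x)\to\frac12+\frac14+\frac14=1$. For the second choice, \eqref{cq} is $O(x^{-2})$.

It remains to bound $F_t$ and $M_t$. If $M$ is replaced by $1$ in the definition of $I(a,b)$, then $\Sigma(a,b)$ is replaced by $Z(a+b)\ll B^3$. Hence $\E_\nu|F_t(z)|^2\ll B^3$. By \eqref{mv0} and independence,
\[
\E_\nu|M_t(z)|^2\ll\prod_{T_J<p\le T}(1+1/p)\ll B^3.
\]
This completes the proof of the proposition, and so of Theorem \ref{thm2}. \qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm3}}

Let $c_1,C_1$ be the constants of Theorem \ref{thm2}.

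\subsection{Proof of Theorem \ref{thm1}}

Let $k$ be any real number, and put
\[
\kappa_0=|k|+2,\qquad W=\log\frac{c_1L}{8\kappa_0^2\log\kappa_0}.
\]
It suffices to prove, with absolute implied constants, that
\begin{equation}\label{goal}
J_k^*(T)\ge L^{2k}\exp\big(k^2W-O(1+k^2)\big).
\end{equation}

Suppose first that $W\ge1$. Every $V$ with $|V-kW|\le\sqrt W$ has $\kappa\le\kappa_0+1$, and so satisfies \eqref{hyp}. For such $V$,
\[
2kV-\frac{V^2}W=k^2W-\frac{(V-kW)^2}W\ge k^2W-1.
\]
Choose $\gg\sqrt W$ of these values, spaced $3C_1$ apart. The corresponding sets of zeros are disjoint, so
\[
J_k^*(T)\gg L^{2k}e^{k^2W-2C_1|k|}\sqrt{W/\log L}.
\]
Since $\log L=W+O(\log\kappa_0)\ll\kappa_0W$, this gives \eqref{goal}.

If $W<1$, apply Theorem \ref{thm2} with $W_0=\log(c_1L/10)$ in place of $W$. Use values $|V|\le\sqrt{W_0}$ with $kV\ge0$, again spaced $3C_1$ apart. This produces $\gg N(T)$ simple critical zeros with $|\zeta'(\rho)|^{2k}\ge L^{2k}e^{-2C_1|k|}$, and \eqref{goal} follows. \qed

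\subsection{Proof of Theorem \ref{thm3}}

For the lower bound, apply Theorem \ref{thm2} with $V+C_1$ in place of $V$ and with $W=\log L-A$, where $A$ is large in terms of $\alpha$. Then $(V+C_1)^2/W=V^2/\log L+O_\alpha(1)$.

For the upper bound we compare $\zeta'(\rho)$ with values of $\zeta$ on the critical line. Put
\[
u(s)=\log^+\Big|e^{-V}\frac{s-1}s\zeta(s)\Big|,\qquad U(t)=\int_{\mathbb R}u\Big(\half+it+\frac{iv}L\Big)\frac{dv}{1+v^2}.
\]
On $\Re s\ge1/2$ the function $u$ is subharmonic and $O(\log(2+|s|))$, so it is bounded by its Poisson integral. Integrating the Poisson kernel gives
\[
\int_0^4\int_{-4}^4u\Big(\half+it+\frac{x+iy}L\Big)\,dy\,dx\ll U(t).
\]
For $10\le t\le T$, the functional equation gives $|\zeta(1-\bar s)|\ll|\zeta(s)|$ in this region. So $\log^+(e^{-V}|\zeta|)$ has integral $O(U(t)+1)$ over the square $|x|,|y|\le4$. By subharmonicity,
\begin{equation}\label{disc}
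\log|\zeta(s)|\le V+O(U(t)+1)\qquad(|s-\half-it|\le3/L).
\end{equation}

Let $C_2$ be a large absolute constant, and suppose that $\rho=\half+i\gamma$ has $0<\gamma\le T$ and $|\zeta'(\rho)|\ge Le^{V+C_2}$. Let $n$ be the number of zeros within $1/L$ of $\rho$, including $\rho$ itself. Jensen's formula for $\zeta(s)/(s-\rho)$, together with \eqref{disc}, gives
\[
n\log3\le O(U(\gamma)+1)-C_2.
\]
Hence $n\ll U(\gamma)$. Moreover $U(\gamma)\ll U(t)$ for $|t-\gamma|\le1/L$. Cutting $(0,T]$ into intervals of length $1/L$, we see that the number of such $\rho$ is
\begin{equation}\label{compare}
\ll L\int_0^{T+1}U(t)\,dt\ll L+L\int_0^{2T}u(\half+it)\,dt=L+L\int_V^\infty m(v)\,dv,
\end{equation}
where $m(v)=\meas\{t\in[0,2T]:\log|\zeta(\half+it)|>v\}$.

Put $V_1=V+\sqrt{\log L}$ and $V_2=(\alpha^2+1)\log L$. Applying Lemma \ref{upper} on dyadic intervals covering $[\sqrt T,2T]$ gives
\[
m(v)\ll_\alpha T\frac{e^{-V^2/\log L}}{\sqrt{\log L}}\,e^{-\alpha(v-V)}\qquad(V\le v\le V_1).
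\]
For $V_1<v\le V_2$ we use $m(v)\le m(V_1)$. For $v>V_2$ the classical second moment of $\zeta$ gives $m(v)\ll TLe^{-2v}$. Altogether \eqref{compare} is
\[
\ll_\alpha TL\frac{e^{-V^2/\log L}}{\sqrt{\log L}}.
\]
Replacing $V$ by $V-C_2$ changes this by a factor $O_\alpha(1)$, which completes the proof. \qed

\end{document}
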